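\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym}
\newtheorem{satz}{Theorem}
\newtheorem{theorem}[satz]{Theorem}
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{corollary}[satz]{Corollary}
\newtheorem{remark}[satz]{Remark}
\newenvironment{proof}{\par\noindent{\it Proof.} }{\hfill$\Box$\par\bigskip}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\cL{\mathcal{L}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cG{\mathcal{G}}
\def\Kl{{\rm Kl}}
\def\tr{{\rm tr}\,}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\title{On the four--fold divisor function beyond the square--root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it \small
We prove that the divisor function $d_4(n)$, $n\le X$, is equidistributed among the reduced residue classes modulo any prime $p\le X^{1/2+o(1)}$.
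The main tool is a form of the Bourgain--Gamburd machine which works without a finite group.
It improves on Parseval's inequality for bilinear forms with the Kloosterman kernel $\Kl(m/n)$ for all lengths up to $p^{1-\eps}$.
}

\section{Introduction}

Let $p$ be a prime, let $a$ be a non--zero residue modulo $p$, and let $d_k(n)$ count the ordered factorizations of $n$ into $k$ positive integers. Put
\[
\Delta_k(X;p,a)=\sum_{n\le X,\ n\equiv a\ ({\rm mod}\ p)} d_k(n)-\frac{1}{p-1}\sum_{n\le X,\ p\nmid n} d_k(n)\,.
\]
The subtracted term has order $X(\log X)^{k-1}/p$. The divisor problem for arithmetic progressions asks how large $p$ can be if $\Delta_k$ is to have smaller order for every $a$.
The Generalized Riemann Hypothesis gives $\Delta_k\ll X^{1/2+o(1)}$, and this says nothing once $p$ reaches $\sqrt X$.

For individual prime moduli this barrier has been passed for $k=2$ and $k=3$.
For $k=2$ Selberg and Hooley reached $p\le X^{2/3-\eps}$.
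For $k=3$ the first result is due to Friedlander and Iwaniec \cite{FI3}, and it was improved in \cite{HB}, \cite{FKM3}, \cite{Sharma}.
For $k=4$ the known exponent goes back to Linnik \cite{Linnik}; see \cite{FIk} for the history and for $k\ge5$.

\begin{theorem}
For any $\eps>0$ there is $\eta>0$ such that $\Delta_4(X;p,a)\ll_\eps X^{1-\eta}/p$ whenever $p\le X^{1/2-\eps}$.
\label{t:Linnik}
\end{theorem}

Larger moduli have been reached for $d_4$ after averaging over the modulus, see, e.g., \cite{WXZ}.
As far as we know, the asymptotic formula in a given class to a given prime modulus $p\ge\sqrt X$ has remained open.
Our main result is the following.

\begin{theorem}
There is an absolute constant $C$ with the following property. Let $0<\delta\le10^{-5}$ and let $X$ be sufficiently large in terms of $\delta$. Then for all primes $p\le X^{1/2+\delta}$ and all $a\in\F_p^*$ one has
\begin{equation}\label{f:d4}
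|\Delta_4(X;p,a)|\le C\delta\cdot\frac{X(\log X)^3}{p}\,.
\end{equation}
In particular, if $p\le X^{1/2+o(1)}$, then, uniformly in $a\in \F_p^*$,
\[
\sum_{n\le X,\ n\equiv a\ ({\rm mod}\ p)} d_4(n)=\frac{1+o(1)}{p-1}\sum_{n\le X,\ p\nmid n} d_4(n)\,.
\]
\label{t:d4}
\end{theorem}

The $o(1)$ in the exponent may tend to zero arbitrarily slowly.
The statement has the same shape as the theorems of Bombieri, Friedlander and Iwaniec \cite{BFI} on primes, but here there is no average over moduli.
We do {\it not} prove the asymptotic formula for $p=X^{1/2+\delta}$ with a fixed $\delta>0$; this stronger problem remains open.
The factor $\delta$ in \eqref{f:d4} comes entirely from factorizations into four numbers of nearly the same size.
For all other factorizations we pass the barrier by a power of $X$, and two of the variables can even be replaced by an arbitrary sequence.

\begin{theorem}
Let $0<\eps\le1/4$ and $\eta=\eps^2/1000$. Let $X,X_1,X_2,N\ge1$ satisfy
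\[
X_1X_2N\le X\,,\qquad N\le X^{1/2-\eps}\,.
\]
Let $I_1\subseteq[1,X_1]$, $I_2\subseteq[1,X_2]$ be intervals of integers and let $|\beta_n|\le1$. Then for all primes $p\le X^{1/2+\eta}$ and all $a\in\F_p^*$ one has
\begin{equation}\label{f:I2}
\sum_{\substack{x\in I_1,\ y\in I_2,\ n\le N\\ xyn\equiv a\ ({\rm mod}\ p)}}\beta_n
-\frac{1}{p-1}\sum_{\substack{x\in I_1,\ y\in I_2,\ n\le N\\ p\nmid xyn}}\beta_n
\ \ll_\eps\ \frac{X^{1-\eta}}{p}\,.
\end{equation}
\label{t:I2}
\end{theorem}

For $p$ close to $\sqrt X$, Weil's bound gives such an estimate if $N\le p^{1/2-\eps}$.
Sums of the same shape, with factorable coefficients, are treated up to $N=p^{5/8-\eps}$ by Khan, Mili\'cevi\'c and Ngo \cite{KMN}.
Theorem \ref{t:I2} allows $N\le p^{1-\eps}$.
Taking for $\beta$ a convolution of intervals and using the divisor bound, we obtain a result on modular hyperbolas.

\begin{corollary}
Let $k\ge3$, let $\eps,\eta$ be as above, let $X_1,\dots,X_k\ge1$ and $X=X_1\cdots X_k$. Suppose that $X_1X_2\ge X^{1/2+\eps}$ and $p\le X^{1/2+\eta}$. Then for any $a\in\F_p^*$ the congruence $x_1\cdots x_k\equiv a\pmod p$ has
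\[
\frac{1}{p-1}\prod_{i=1}^k\left(\lfloor X_i\rfloor-\lfloor X_i/p\rfloor\right)+O_{k,\eps}\left(\frac{X^{1-\eta/2}}{p}\right)
\]
solutions with $1\le x_i\le X_i$. For $k=4$ the condition on $X_1X_2$ holds, after reordering, as soon as $\max X_i\ge X^{2\eps}\min X_i$.
\end{corollary}

These results follow from a bound for bilinear forms with the Kloosterman sums
\[
\Kl(x)=p^{-1/2}\sum_{t\in\F_p^*}\psi(t+x/t)\,,\qquad \psi(x)=e^{2\pi ix/p}\,.
\]

\begin{theorem}
Let $0<\eps\le1$, let $1\le M,N\le p^{1-\eps}$ and $a\in\F_p^*$. Then for any complex numbers $\alpha_m$, $\beta_n$ one has
\begin{equation}\label{f:bilinear}
\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_n\Kl(am/n)\ll_\eps p^{1/2-\eps^2/64}\,\|\alpha\|\,\|\beta\|\,.
\end{equation}
\label{t:bilinear}
\end{theorem}

Parseval's identity gives \eqref{f:bilinear} with the factor $p^{1/2}$.
This is sharp for $M=1$, $N=p-1$, so the exponent $1$ in the range of the theorem cannot be increased.
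The completion method \cite[Theorem 1.17]{FKMp} beats $p^{1/2}$ when one of the two lengths is at most $p^{1/2-\eps}$ and the other is at most $p^{1-\eps}$. The method of \cite{KMS} works when both lengths are close to $p^{1/2}$.

The proof of Theorem \ref{t:bilinear} follows the scheme of Sarnak--Xue \cite{SX} and Bourgain--Gamburd \cite{BG}. One bounds the trace of a power of an averaging operator and then shows that one large eigenvalue would produce many.
Our operator is the average of the conjugates of a single map by a short interval of translations.
For M\"obius maps this device is used in \cite{MMS} and \cite{Sh_girth}.
M\"obius maps correspond to the product kernel $\Kl(mn)$, which comes from a representation of ${\rm SL}_2(\F_p)$, see \cite{Sh_Kl}, \cite{Pascadi}.

For the kernel $\Kl(m/n)$ no such group is available, so we can use neither a product theorem nor quasirandomness.
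In Section \ref{sec:traces} we replace the former by an estimate for complete exponential sums, combined with a moment argument of Pisier \cite{Pisier}.
In Section \ref{sec:bilinear} we replace the latter by the invariance of the kernel under $(m,n)\mapsto(rm,rn)$.
Theorems \ref{t:I2} and \ref{t:d4} are derived in Section \ref{sec:divisors}. The Appendix contains an upper bound for the nearly equal factorizations.

\section{Definitions}
\label{sec:def}

We put $[R]=\{1,\dots,R\}$. Logarithms are natural unless a base is shown. A subscript on $\ll$ or $O$ lists the parameters on which the constant may depend. Division inside $\psi$ and $\Kl$ takes place in $\F_p$.

For a vector, $\|\cdot\|$ is the $\ell^2$--norm. An operator is a {\it contraction} if its operator norm is at most one.
The Schatten norm $\|A\|_k$ is the $\ell^k$--norm of the sequence of singular values of $A$, and H\"older's inequality reads
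\[
|\tr(A_1\cdots A_k)|\le\|A_1\|_k\cdots\|A_k\|_k\,.
\]
On $\ell^2(\F_p)$ we use the unitary operators
\[
\widehat\alpha(y)=p^{-1/2}\sum_m\alpha(m)\psi(my)\,,\qquad (\tau_cf)(y)=f(y-c)\,.
\]

Define $T:\ell^2(\F_p)\to\ell^2(\F_p^*)$ by
\[
(Tf)(n)=p^{-1/2}\sum_{y\ne0}f(y)\,\psi\left(\frac{1}{ny}\right).
\]
It is composed of restrictions, permutations and a Fourier transform, so it is a contraction.
For $m\neq 0$ the substitution $t=my$ gives $\Kl(m/n)=p^{-1/2}\sum_{y\neq0}\psi(my+1/(ny))$. Hence, if $\alpha(0)=0$, then
\begin{equation}\label{f:T}
(T\widehat\alpha)(n)=p^{-1/2}\sum_m\alpha(m)\Kl(m/n)\,.
\end{equation}
For $\lambda,c\in\F_p$ let $E_\lambda=T^*\psi(\lambda\,\cdot)\,T$, where the middle factor is a multiplication operator, and let $E_{c,\lambda}=\tau_cE_\lambda\tau_{-c}$.
These are contractions on $\ell^2(\F_p)$, and $E_{c,\lambda}^*=E_{c,-\lambda}$. The matrix entries are
\begin{equation}\label{f:kernel}
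E_{c,\lambda}(y,y')=\frac1p\sum_{n\ne0}\psi\left(\lambda n+\frac1n\Big(\frac{1}{y'-c}-\frac{1}{y-c}\Big)\right)
\end{equation}
if $y,y'\ne c$, and they vanish otherwise.

\bigskip

A {\it sheaf} is a constructible $\overline{\mathbb Q}_\ell$--sheaf, $\ell\ne p$, and cohomology is taken over $\overline{\F}_p$.
We write $\cL_\psi(f)$ and $\cL_\chi(f)$ for the Artin--Schreier and Kummer sheaves attached to a function $f$.
We need four standard facts.

\medskip

$(A)$ Let $V\subseteq\A^r$ be defined over $\F_p$ by at most $r$ equations of degree at most two, and let $f$ be a polynomial of degree at most two. Then $\sum_{x\in V(\F_p)}\psi(f(x))$ is the alternating sum of the traces of Frobenius on the spaces $H^i_c(V,\cL_\psi(f))$. The eigenvalues on $H^i_c$ have modulus at most $p^{i/2}$ \cite[3.3.4]{WeilII}, and the sum of the dimensions is $O_r(1)$ \cite[Theorem 12]{Katz_Betti}.

\medskip

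$(B)$ Let $\cG$ be a sheaf on $\A^k$. Then for all $\lambda$ in a dense open subset of $\A^k$ one has $H^i_c(\A^k,\cG\otimes\cL_\psi(\lambda\cdot n))=0$ for $i>k$. Indeed, $\cG[k]$ is semiperverse, and the Fourier transform preserves semiperversity \cite{KL}, \cite[1.3.2.3]{Laumon}.

\medskip

$(C)$ Let $p$ be odd. The direct image with compact support of $\cL_\psi(t+x/t)$ under the map $\Gm\times\A^1\to\A^1$, $(t,x)\mapsto x$, is a single sheaf $\cK$ placed in degree one. It is lisse on $\Gm$, and its local monodromy at $0$ is unipotent. On the punctured strict localization at $\infty$ it is the direct image of $\cL_\psi(2s)\otimes\cL_\chi(s)$ under $s\mapsto x=s^2$, where $\chi$ is the quadratic character \cite[4.1.1, 10.4.5]{Katz_GKM}.

\medskip

$(D)$ Let $Y,\Lambda$ be varieties. The pullback to $Y\times\Lambda$ of a sheaf on $Y$ is locally acyclic over $\Lambda$. If $Y$ is proper and $\cM$ is a sheaf on $Y\times\Lambda$ which is locally acyclic over $\Lambda$, then all direct images $R^i\cM$ on $\Lambda$ are lisse \cite[Th.\ finitude, 2.16 and Appendice, 2.4]{SGA}. By definition, local acyclicity at a geometric point depends only on the restriction of the sheaf to the strict localization at that point, and it is preserved by extensions.

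\section{On traces of products of Kloosterman operators}
\label{sec:traces}

A product of contractions on $\ell^2(\F_p)$ can have trace as large as $p$. We show that a product of operators $E_{c,\lambda}$ has bounded trace if no point $c$ is repeated. It is essential for us that {\it all} non--zero $\lambda$ are allowed, because later they will run over a very short progression.

\begin{theorem}
Let $p$ be odd and $k\ge2$. Let $c_1,\dots,c_k\in\F_p$ be distinct and let $\lambda_1,\dots,\lambda_k\in\F_p^*$. Then
\[
\tr(E_{c_1,\lambda_1}\cdots E_{c_k,\lambda_k})\ll_k1\,.
\]
\label{t:trace}
\end{theorem}
\begin{proof}
Indices are read modulo $k$. Put
\[
U=\prod_{i=1}^k\left(\A^1\setminus\{c_{i-1},c_i\}\right),\qquad V=U\times\Gm^k\,,\qquad\Lambda=\Gm^k\,,
\]
and for $(y,n)\in V$, $\lambda\in\Lambda$ let
\[
z_i(y)=\frac{1}{y_{i+1}-c_i}-\frac{1}{y_i-c_i}\,,\qquad
f_\lambda(y,n)=\sum_{i=1}^k\left(\lambda_in_i+\frac{z_i(y)}{n_i}\right).
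\]
By \eqref{f:kernel} the trace equals $p^{-k}\sum_{V(\F_p)}\psi(f_\lambda)$.
Take as coordinates $y_i$, $n_i$, $1/n_i$, $1/(y_i-c_i)$ and $1/(y_{i+1}-c_i)$. Then $V$ is given by $3k$ quadratic equations in $\A^{5k}$ and $f_\lambda$ is a quadratic polynomial. By $(A)$ it is therefore enough to prove that
\begin{equation}\label{f:vanishing}
H^i_c(V,\cL_\psi(f_\lambda))=0\qquad\mbox{for all } i>2k
\end{equation}
and for every $\lambda\in\Lambda$. We first do this for generic $\lambda$. Then we show that the dimensions of these spaces do not depend on $\lambda$.

\medskip

Fix $n\in\Gm^k$. The function $\sum_iz_i(y)/n_i$ is the sum of the one--variable functions
\[
\frac{1}{n_{i-1}(y_i-c_{i-1})}-\frac{1}{n_i(y_i-c_i)}\,,\qquad i\in[k]\,.
\]
Each of them has a simple pole, since $c_{i-1}\ne c_i$. So its Artin--Schreier sheaf on $\A^1\setminus\{c_{i-1},c_i\}$ is geometrically non--trivial and has only $H^1_c$.
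By the K\"unneth formula, the direct image with compact support of $\cL_\psi(\sum z_i/n_i)$ on $\Gm^k$ is a single sheaf $\cG$ in degree $k$. Thus
\[
H^i_c(V,\cL_\psi(f_\lambda))=H^{i-k}_c(\Gm^k,\cG\otimes\cL_\psi(\lambda\cdot n))\,.
\]
Extending $\cG$ by zero to $\A^k$ and applying $(B)$, we get \eqref{f:vanishing} on a dense open subset of $\Lambda$.

\medskip

Now we integrate in the other order. Let $Y=(\PP^1)^k$. Consider the sheaf $(\lambda_iz_i)^*\cK$ on the open set
\[
W_i=\{(y,\lambda)\in Y\times\Lambda~:~y_i,y_{i+1}\notin\{c_i,\infty\}\}\,,
\]
and let $\cM_i$ be its extension by zero to $Y\times\Lambda$. Put $\cM=\cM_1\otimes\dots\otimes\cM_k$, and notice that $\bigcap_iW_i=U\times\Lambda$.
The substitution $t_i=\lambda_in_i$ turns $f_\lambda$ into $\sum_i(t_i+\lambda_iz_i/t_i)$. By $(C)$, base change and the K\"unneth formula, $H^i_c(V,\cL_\psi(f_\lambda))$ is the stalk at $\lambda$ of the $(i-k)$th direct image of $\cM$ on $\Lambda$.
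Since $\Lambda$ is connected, $(D)$ reduces our task to showing that $\cM$ is locally acyclic over $\Lambda$.

Fix a geometric point $\xi=(y^0,\lambda^0)$ of $Y\times\Lambda$ and let $S$ be the strict localization at $\xi$. For $l\in[k]$ put
\[
v_l=\left\{\begin{array}{ll}
(y_l-c_i)/\lambda_i & \mbox{if } y_l^0=c_i \mbox{ for some } i\,,\\
y_l & \mbox{if } y_l^0\notin\{c_1,\dots,c_k\}\,.
\end{array}\right.
\]
This is well defined because the $c_i$ are distinct. The map $(y,\lambda)\mapsto(v,\lambda)$ is an automorphism of $Y\times\Lambda$ over $\Lambda$.
Call a sheaf on $S$ {\it good} if it has a finite filtration whose quotients are pullbacks of sheaves on $Y$ under $v:S\to Y$.
A tensor product of good sheaves is good. By $(D)$, a sheaf whose restriction to $S$ is good is locally acyclic at $\xi$. So it suffices to check that each $\cM_i$ is good on $S$.

On $S$ the condition $y_l\ne\infty$ means $v_l\ne\infty$. The condition $y_l\ne c_i$ is automatic if $y^0_l\ne c_i$, and it means $v_l\ne0$ otherwise. Hence $W_i\cap S$ is the preimage under $v$ of an open set. In particular, restricting a good sheaf to $W_i\cap S$ and extending it by zero gives a good sheaf. There are three cases.

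\medskip

$1)$ Suppose that $y_i^0=y^0_{i+1}=c_i$. Then $\lambda_iz_i=1/v_{i+1}-1/v_i$, and $\cM_i$ itself is a pullback under $v$.

\medskip

$2)$ Suppose that neither $y_i^0$ nor $y_{i+1}^0$ equals $c_i$. Then $\lambda_iz_i$ is a regular function on $S$, even if one of the two points is $\infty$. It is enough to show that $(\lambda_iz_i)^*\cK$ is good on $S$.

If $y_i^0\ne y_{i+1}^0$, then $\lambda_iz_i$ is a unit. So this sheaf is lisse on $S$, and therefore constant.

If $y_i^0=y_{i+1}^0$, then $\lambda_iz_i$ maps $S$ to the strict localization of $\A^1$ at $0$. There, by unipotence, $\cK$ is a successive extension of constant sheaves on the closed point and of constant sheaves on its complement, all extended by zero.
The zero set of $\lambda_iz_i$ is $\{y_i=y_{i+1}\}$. It coincides with $\{v_i=v_{i+1}\}$, because the same substitution was made in both variables. Hence $(\lambda_iz_i)^*\cK$ is good.

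\medskip

$3)$ Suppose that exactly one of $y_i^0$, $y^0_{i+1}$ equals $c_i$. Put $w=-v_i$ if it is $y_i^0$, and $w=v_{i+1}$ if it is $y_{i+1}^0$. Then $w(\xi)=0$ and
\[
\lambda_iz_i=\frac1w+b=\frac{1+bw}{w}
\]
with $b$ regular on $S$. By Hensel's lemma $1+bw=\rho^2$, where $\rho(\xi)=1$. As $p$ is odd, $\rho+1$ is a unit, and $\rho=1+b'w$ with $b'=b/(\rho+1)$ regular.

Let $S'\to S$ be the double cover $u^2=w$; it is again strictly local. Over $\{w\ne0\}$ the covers $s^2=\lambda_iz_i$ and $s^2=1/w$ are both identified with $S'$, by means of
\[
s=\frac{\rho}{u}=\frac1u+b'u\qquad\mbox{and}\qquad s=\frac1u\,,
\]
respectively. The sheaves $\cL_\psi(2b'u)$ and $\cL_\chi(\rho)$ are lisse on all of $S'$, so they are trivial. Thus the two pullbacks of $\cL_\psi(2s)\otimes\cL_\chi(s)$ to $S'\setminus\{u=0\}$ are isomorphic. Taking direct images and using $(C)$, we get
\[
(\lambda_iz_i)^*\cK\cong(1/w)^*\cK\qquad\mbox{on } S\setminus\{w=0\}\,.
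\]
The right--hand side is a pullback under $v$, so $\cM_i$ is good.

\medskip

We have shown that $\cM$ is locally acyclic over $\Lambda$. Hence \eqref{f:vanishing} holds for all $\lambda\in\Lambda$, and the theorem follows.
\end{proof}

Products with a repeated point $c$ need no separate geometric study. They are removed by the next lemma, which is an approximate form of Pisier's inequality \cite{Pisier} and is proved by his argument.

\begin{lemma}
Let $k\ge2$ be even and let $Q_1,\dots,Q_R$ be Hermitian contractions on a space of dimension $p$. Suppose that $A\ge0$ and $|\tr(Q_{c_1}\cdots Q_{c_k})|\le A$ whenever $c_1,\dots,c_k\in[R]$ are distinct. Then $B=R^{-1}\sum_{c\in[R]}Q_c$ satisfies
\[
\tr B^k\le2A+(2\cdot k!)^{k/2}\,pR^{-k/2}\,.
\]
\label{l:moment}
\end{lemma}
\begin{proof}
Put $x=\|B\|_k$, so that $x^k=\tr B^k$, and put $\omega=p^{1/k}R^{-1/2}$.
For a partition $\pi$ of $[k]$ let
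\[
\Sigma_\pi=R^{-k}\sum\tr(Q_{c_1}\cdots Q_{c_k})\,,
\]
where the sum is over the tuples in $[R]^k$ which are constant on each block of $\pi$.
By M\"obius inversion in the lattice of partitions, the same expression summed over tuples of distinct indices equals $\sum_\pi\mu(\pi)\Sigma_\pi$. Here
\[
\mu(\pi)=\prod_{P\in\pi}(-1)^{|P|-1}(|P|-1)!\,,\qquad\sum_\pi|\mu(\pi)|=k!\,.
\]
The partition into singletons contributes $x^k$.
Any other partition has $s\le k-2$ singletons and at most $(k-s)/2$ larger blocks.
Fix the indices on the larger blocks and sum over the rest. We obtain the trace of a product of $s$ copies of $RB$ and $k-s$ contractions, in some order. A contraction has Schatten $k$--norm at most $p^{1/k}$, so H\"older's inequality gives
\[
|\Sigma_\pi|\le R^{-k}R^{(k-s)/2}(Rx)^sp^{(k-s)/k}=x^s\omega^{k-s}\,.
\]
If $x^2\le2\cdot k!\,\omega^2$, then the required bound holds. Otherwise $\omega<x$, and
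\[
x^k\le A+k!\,x^{k-2}\omega^2\le A+x^k/2\,.
\]
So $x^k\le2A$ in this case.
\end{proof}

\section{On bilinear forms with Kloosterman sums}
\label{sec:bilinear}

Here we prove Theorem \ref{t:bilinear}. By the Cauchy--Schwarz inequality it follows from the next statement.

\begin{theorem}
Let $0<\eps\le1$, let $1\le M,N\le p^{1-\eps}$ and $a\in\F_p^*$. Let $\alpha$ be supported on the integers in $[1,M]$, with $\|\alpha\|=1$. Then
\[
\sigma:=\frac1p\sum_{n\le N}\Big|\sum_{m\le M}\alpha_m\Kl(am/n)\Big|^2\ll_\eps p^{-\eps^2/32}\,.
\]
\label{t:sigma}
\end{theorem}
\begin{proof}
By \eqref{f:T} we have $\sigma\le1$, so we may assume that $p$ is large in terms of $\eps$. Put
\[
R=\lfloor p^{\eps/3}\rfloor\ge10\,,\qquad k=2\lceil4/\eps\rceil\,.
\]
Then $8/\eps\le k\le10/\eps$ and
\begin{equation}\label{f:R}
R^2\max\{M,N\}\le p/R\,.
\end{equation}
Consider the Fej\'er kernel
\[
\varphi(n)=\Big|\frac1R\sum_{0\le j<R}\psi(jn)\Big|^2=\sum_{|j|<R}w_j\psi(jn)\,,\qquad w_j=\frac{R-|j|}{R^2}\,.
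\]
We have $\sum_jw_j=1$ and $w_0=1/R$. By \eqref{f:R}, $\varphi(n)\ge\cos^2(2\pi/R)\ge1/2$ for $1\le n\le RN$. Define
\[
Q=\sum_{0<|j|<R}w_jE_{aj}\,,\qquad Q_c=\tau_cQ\tau_{-c}\,,\qquad B=\frac1R\sum_{c\in[R]}Q_c\,.
\]
These are Hermitian contractions. Expanding each $Q_c$ and applying Theorem \ref{t:trace}, we see that the hypothesis of Lemma \ref{l:moment} holds with $A=O_k(1)$. Since $pR^{-k/2}\ll_\eps1$, we get
\begin{equation}\label{f:trB}
\tr B^k\ll_\eps1\,.
\end{equation}

Next we construct many vectors on which $B$ is large.
For a prime $r\le R$ define $\alpha^{(r)}(rm)=\alpha_m$, and let $\alpha^{(r)}$ vanish at the other integers. It is supported in $[1,RM]\subseteq[1,p-1]$, so we can regard it as a unit vector in $\ell^2(\F_p)$. Let $f_r$ be its Fourier transform. By \eqref{f:T},
\[
(Tf_r)(rn/a)=p^{-1/2}\sum_{m\le M}\alpha_m\Kl(am/n)\,,
\]
and the right--hand side does not depend on $r$. As $\varphi\ge0$, it follows that
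\[
\langle Qf_r,f_r\rangle+\frac{\|Tf_r\|^2}{R}=\sum_{n\in\F_p^*}\varphi(an)|Tf_r(n)|^2
\ge\sum_{n\le N}\varphi(rn)|Tf_r(rn/a)|^2\ge\frac\sigma2\,.
\]
The vector $\tau_{-c}f_r$ is the Fourier transform of $\psi(cm)\alpha^{(r)}(m)$. So for $c\in[R]$ inequality \eqref{f:R} gives $\|\tau_{-c}f_r-f_r\|\le2\pi/R$. Therefore $\langle Q_cf_r,f_r\rangle$ differs from $\langle Qf_r,f_r\rangle$ by at most $4\pi/R$, and
\[
\langle Bf_r,f_r\rangle\ge\frac\sigma2-\frac{14}{R}\,.
\]
If $\sigma\le56/R$, then we are done. Otherwise the spectral theorem and Jensen's inequality give
\begin{equation}\label{f:lower}
\langle B^kf_r,f_r\rangle\ge(\sigma/4)^k\qquad\mbox{for every prime } r\le R\,.
\end{equation}

Finally, the vectors $f_r$ satisfy a Bessel inequality. A positive integer below $p$ has at most $\log_2p$ prime factors, so for any complex $\gamma_r$ one has
\[
\Big\|\sum_r\gamma_rf_r\Big\|^2=\sum_{1\le m<p}\Big|\sum_{r\mid m}\gamma_r\alpha_{m/r}\Big|^2\le\log_2p\cdot\sum_r|\gamma_r|^2\,.
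\]
In other words, the positive operator $f\mapsto\sum_r\langle f,f_r\rangle f_r$ has norm at most $\log_2p$. Since $B^k$ is positive as well,
\[
\sum_r\langle B^kf_r,f_r\rangle\le\log_2p\cdot\tr B^k\,.
\]
There are $\gg R/\log R$ primes $r\le R$. Hence \eqref{f:trB} and \eqref{f:lower} imply
\[
\sigma\ll_\eps\left(\frac{\log^2p}{R}\right)^{1/k}\ll_\eps p^{-\eps^2/30}\log p\ll_\eps p^{-\eps^2/32}\,,
\]
which is the desired bound.
\end{proof}

\section{Applications to the divisor problem}
\label{sec:divisors}

We begin with Theorem \ref{t:I2}. For small moduli we use the fourth moment bound of Ayyad, Cochrane and Zheng \cite{ACZ}: for any interval $I$ of integers,
\begin{equation}\label{f:ACZ}
\frac{1}{p-1}\sum_{\chi\ne\chi_0}\Big|\sum_{x\in I}\chi(x)\Big|^4\ll|I|^2\log^2p\,,
\end{equation}
where $\chi$ runs over the non--principal characters modulo $p$.

\bigskip

\begin{proof}
Let $\Delta$ be the left--hand side of \eqref{f:I2}. We may assume that $X$ is large in terms of $\eps$. Increasing $X_1$, we may assume that $X_1X_2N=X$, so that $X_1X_2\ge X^{1/2+\eps}$. Splitting $\beta$ into four parts, we may also assume that $0\le\beta_n\le1$.

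First let $p\le X^{1/2-2\eta}$. Expand the congruence in characters, and use H\"older's inequality, \eqref{f:ACZ} and the bound
\[
\frac1{p-1}\sum_\chi\Big|\sum_{n\le N}\beta_n\chi(n)\Big|^2\le N\left(1+\frac Np\right).
\]
This gives
\[
\Delta\ll X^{1/2}\left(1+\sqrt{N/p}\right)\log X=\frac{X^{1/2}(p+\sqrt{Np})}{p}\log X\ll_\eps\frac{X^{1-\eta}}{p}\,.
\]

From now on $X^{1/2-2\eta}<p\le X^{1/2+\eta}$. Put
\[
Z=X^\eta\,,\qquad H_i=\frac{pZ^2}{X_i}\,,\qquad M=H_1H_2\,.
\]
Then $N/p\le X^{2\eta-\eps}$ and $M/p\le X^{5\eta-\eps}$. Since $5\eta\le\eps/4$ and $p\le X^{3/4}$, we have
\begin{equation}\label{f:MN}
M,N\le p^{1-\eps}\,.
\end{equation}

Let us smooth the intervals. Let $I_i=[u,v]\cap\Z$ with integers $u\le v$, and let $Y_i=X_i/Z$.
Choose a smooth function $W_i^+$ which equals $1$ on $[u,v]$ and vanishes outside $(u-Y_i,v+Y_i)$.
Choose a smooth function $W_i^-$ which equals $1$ on $[u-1+Y_i,v+1-Y_i]$ and vanishes outside $(u-1,v+1)$; if $v-u+2<2Y_i$, take $W_i^-=0$.
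We can arrange that $0\le W_i^\pm\le1$ and that their $j$th derivatives are $O_j(Y_i^{-j})$. On the integers we have
\[
W_i^-\le1_{I_i}\le W_i^+\,,\qquad\sum_{x\in\Z}\left(W_i^+(x)-W_i^-(x)\right)\le4Y_i\,.
\]
Both sums in \eqref{f:I2} are monotone in the weights attached to $x$ and $y$. The second term changes by $O(X/(pZ))$ when the weights $W_i^-$ are replaced by $W_i^+$. So it is enough to prove \eqref{f:I2} with smooth weights $W_i=W_i^\pm$ in place of the intervals.

For $b\in\F_p^*$ let
\[
F(b)=\sum_{xy\equiv b\ ({\rm mod}\ p)}W_1(x)W_2(y)\,,
\]
and let $\overline F$ be the mean of $F$ over $\F_p^*$. Since $N<p$, the quantity to be estimated is $\sum_{n\le N}\beta_n(F(a/n)-\overline F)$.
Write $\widetilde W_i(\xi)=\int W_i(x)e^{-2\pi i\xi x}\,dx$. Poisson summation gives
\[
F(b)=\frac{1}{p^2}\sum_{h_1,h_2\in\Z}\widetilde W_1\Big(\frac{h_1}{p}\Big)\widetilde W_2\Big(\frac{h_2}{p}\Big)\sum_{t\in\F_p^*}\psi(h_1t+h_2b/t)\,.
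\]
The terms with $p\mid h_1h_2$ do not depend on $b$. In the other terms the inner sum is $\sqrt p\,\Kl(bh_1h_2)$, and the mean of $\Kl$ over $\F_p^*$ is $p^{-1/2}(p-1)^{-1}$.
Further, $\widetilde W_i(\xi)\ll_AX_i(1+Y_i|\xi|)^{-A}$ for every $A\ge0$. If $|h_i|>H_i$, then $Y_i|h_i|/p>Z$, so these frequencies are negligible. We arrive at
\[
F(b)-\overline F=p^{-3/2}\sum_{1\le|m|\le M}\alpha_m\left(\Kl(bm)-\frac{1}{\sqrt p\,(p-1)}\right)+O_\eps(X^{-10})\,,
\]
where
\[
\alpha_m=\sum_{h_1h_2=m,\ |h_i|\le H_i}\widetilde W_1\Big(\frac{h_1}{p}\Big)\widetilde W_2\Big(\frac{h_2}{p}\Big)\ll X_1X_2\,d_2(|m|)\,.
\]
By the divisor bound,
\[
\|\alpha\|\,\|\beta\|\ll_\eps Z\,X_1X_2\sqrt{MN}=pZ^3X^{1/2}\,.
\]
In view of \eqref{f:MN} we can apply Theorem \ref{t:bilinear}, with $a$ for positive $m$ and with $-a$ for negative $m$. The subtracted constant contributes only $O(p^{-2}\|\alpha\|\|\beta\|)$. Hence
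\[
\sum_{n\le N}\beta_n\left(F(a/n)-\overline F\right)\ll_\eps p^{-\eps^2/64}Z^3X^{1/2}\,.
\]
Since $p\ge X^{2/5}$, we have $p^{-\eps^2/64}\le X^{-6\eta}$. Also $X^{1/2}\le X^{1+\eta}/p$. So the last expression is $O_\eps(X^{1-2\eta}/p)$, and \eqref{f:I2} is proved.
\end{proof}

To pass to $d_4$ we need an upper bound for the factorizations which Theorem \ref{t:I2} does not cover. Let $D(n)$ be the number of quadruples of positive integers with $n_1n_2n_3n_4=n$ and $\max n_i\le X^{3\eps}\min n_i$. The next lemma is proved in the Appendix.

\begin{lemma}
Let $0<\eps\le1/10$, let $X$ be sufficiently large in terms of $\eps$, let $p\le X^{2/3}$ and $b\in\F_p^*$. Then
\[
\sum_{n\le X,\ n\equiv b\ ({\rm mod}\ p)}D(n)\ll\eps^2\cdot\frac{X(\log X)^3}{p}
\]
with an absolute implied constant.
\label{l:balanced}
\end{lemma}

We now deduce Theorem \ref{t:d4}.

\bigskip

\begin{proof}
Let $\eps=(1000\delta)^{1/2}\le1/10$, so that $\eta=\delta$ in Theorem \ref{t:I2}. Put $\theta=X^{-\delta/10}$.
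Divide the quadruples of positive integers into the boxes
\[
\prod_{i=1}^4\left[\frac{X_i}{1+\theta},\,X_i\right),
\]
where each $X_i$ has the form $(1+\theta)^j$, $j\ge1$. Keep the boxes with $X_1X_2X_3X_4\le X$. There are $O(\theta^{-4}\log^4X)$ of them.

If a quadruple has product $n\le X$ and lies in none of these boxes, then $n>X(1+\theta)^{-4}$. Each residue class contains $O(\theta X/p)$ such integers $n$. By the divisor bound, these quadruples contribute $O_\delta(X^{1-\delta/20}/p)$ to $\Delta_4(X;p,a)$.

Take one of the boxes we have kept, and order its sides so that $X_1\ge X_2\ge X_3\ge X_4$. Put $N=X_3X_4$.
If $N\le X^{1/2-\eps}$, then we apply Theorem \ref{t:I2}. For $\beta_n$ we take the number of representations $n=n_3n_4$ with $n_3,n_4$ in the last two sides, divided by $\max_{n\le X}d_2(n)\ll_\delta X^{\delta/20}$. All such boxes together contribute
\[
\ll_\delta\theta^{-4}(\log X)^4\,X^{\delta/20}\cdot\frac{X^{1-\delta}}{p}\ll_\delta\frac{X^{1-\delta/2}}{p}\,.
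\]

If $N>X^{1/2-\eps}$, then
\[
\frac{X_1}{X_4}\le\frac{X_1X_2}{X_3X_4}\le\frac{X}{N^2}<X^{2\eps}\,.
\]
So every quadruple in such a box is counted by $D(n)$ for some $n\le X$.
Apply Lemma \ref{l:balanced} with $b=a$ to the first sum in $\Delta_4(X;p,a)$, and average it over $b\in\F_p^*$ for the second sum. These boxes contribute $O(\eps^2X(\log X)^3/p)$ in total.

Since $\eps^2=1000\delta$, we obtain \eqref{f:d4} for large $X$. The second assertion follows because $\delta$ can be taken arbitrarily small.
\end{proof}

\begin{remark}
If all four sides of a box are close to $\sqrt p$, then both lengths $M$ and $N$ in the proof of Theorem \ref{t:I2} are close to $p$. There is then no room for the dilations used in Section \ref{sec:bilinear}. A power saving for these boxes is all that is missing for the asymptotic formula with a fixed exponent greater than $1/2$.
\end{remark}

\section{Appendix}

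Here we prove Lemma \ref{l:balanced}. The letter $q$ denotes a prime. We use Shiu's theorem \cite{Shiu} in the following form: if $f$ is multiplicative, $0\le f\le d_4$, $p\le X^{2/3}$ and $b\in\F_p^*$, then
\begin{equation}\label{f:Shiu}
\sum_{n\le X,\ n\equiv b\ ({\rm mod}\ p)}f(n)\ll\frac{X}{p\log X}\exp\Big(\sum_{q\le X}\frac{f(q)}{q}\Big)\,.
\end{equation}
The close divisors are detected by a Fourier integral, as in the work of Hooley \cite{Hooley}.

\bigskip

\begin{proof}
Let $L=3\eps\log X$. The function $\int_{-1}^1(1-|t|)e^{itu}\,dt$ is non--negative, and it exceeds $0.9$ for $|u|\le1$. Using it with $u=L^{-1}\log(n_j/n_4)$, $j=1,2,3$, we get
\[
D(n)\le2\int_{[-1,1]^3}|f_t(n)|\,dt_1\,dt_2\,dt_3\,,\qquad
f_t(n)=\sum_{n_1n_2n_3n_4=n}\ \prod_{j=1}^4n_j^{it_j/L}\,,
\]
where $t_4=-(t_1+t_2+t_3)$. The function $|f_t|$ is multiplicative and does not exceed $d_4$. By \eqref{f:Shiu} it suffices to show that
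\begin{equation}\label{f:integral}
\int_{[-1,1]^3}\exp\Big(\sum_{q\le X}\frac{|f_t(q)|}{q}\Big)\,dt\ll\eps^2(\log X)^4\,.
\end{equation}

We may assume that $t_1,\dots,t_4$ are distinct. Put $s=\max_{j,l}|t_j-t_l|\le4$. Since the $t_j$ sum to zero, $|t_j|\le s$ for all $j$. So the set where $s\le3\eps$ has measure $O(\eps^3)$, and it contributes $O(\eps^3\log^4X)$ to \eqref{f:integral}.

Let $s>3\eps$ and $y=e^{L/s}$. Then $2\le y<X$ for large $X$. For $q\le y$ we use $|f_t(q)|\le4$. For $q>y$ we use
\[
|f_t(q)|\le1+\frac{|f_t(q)|^2}{4}=2+\frac12\sum_{j<l}\cos\frac{(t_j-t_l)\log q}{L}\,.
\]
If $0<\tau\le1/\log y$, then the prime number theorem and partial summation give
\[
\sum_{y<q\le X}\frac{\cos(\tau\log q)}{q}=\int_{\tau\log y}^{\tau\log X}\frac{\cos u}{u}\,du+O(1)\le\log\frac{1}{\tau\log y}+O(1)\,.
\]
We take $\tau=|t_j-t_l|/L$, so that $\tau\log y=|t_j-t_l|/s$. It follows that the integrand in \eqref{f:integral} is
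\[
\ll(\log y)^2(\log X)^2\prod_{j<l}\left(\frac{s}{|t_j-t_l|}\right)^{1/2}
=9\eps^2(\log X)^4\cdot s\prod_{j<l}|t_j-t_l|^{-1/2}\,.
\]

It remains to see that $s\prod_{j<l}|t_j-t_l|^{-1/2}$ is integrable.
For each ordering of $t_1,\dots,t_4$ the three consecutive gaps $g_1,g_2,g_3\in(0,4]$ are linear coordinates. We have $s=g_1+g_2+g_3$ and
\[
\prod_{j<l}|t_j-t_l|=g_1g_2g_3\,(g_1+g_2)(g_2+g_3)\,s\,.
\]
The larger of the two brackets is at least $s/2$, and the smaller is $\gg(g_1g_2g_3)^{1/2}$. So our function is $O((g_1g_2g_3)^{-3/4})$, which is integrable on $(0,4]^3$. This proves \eqref{f:integral} and the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACZ} A. Ayyad, T. Cochrane, Z. Zheng, {\it The congruence $x_1x_2\equiv x_3x_4\pmod p$, the equation $x_1x_2=x_3x_4$, and mean values of character sums,} J. Number Theory 59 (1996), 398--413.

\bibitem{BFI} E. Bombieri, J. B. Friedlander, H. Iwaniec, {\it Primes in arithmetic progressions to large moduli. II,} Math. Ann. 277 (1987), 361--393; {\it III,} J. Amer. Math. Soc. 2 (1989), 215--224.

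\bibitem{BG} J. Bourgain, A. Gamburd, {\it Uniform expansion bounds for Cayley graphs of ${\rm SL}_2(\F_p)$,} Ann. of Math. 167 (2008), 625--642.

\bibitem{SGA} P. Deligne, {\it Cohomologie \'etale (SGA $4\frac12$),} Lecture Notes in Math. 569, Springer, 1977.

\bibitem{WeilII} P. Deligne, {\it La conjecture de Weil. II,} Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{FKMp} \'E. Fouvry, E. Kowalski, Ph. Michel, {\it Algebraic trace functions over the primes,} Duke Math. J. 163 (2014), 1683--1736.

\bibitem{FKM3} \'E. Fouvry, E. Kowalski, Ph. Michel, {\it On the exponent of distribution of the ternary divisor function,} Mathematika 61 (2015), 121--144.

\bibitem{FI3} J. B. Friedlander, H. Iwaniec, {\it Incomplete Kloosterman sums and a divisor problem,} Ann. of Math. 121 (1985), 319--350.

\bibitem{FIk} J. B. Friedlander, H. Iwaniec, {\it The divisor problem for arithmetic progressions,} Acta Arith. 45 (1985), 273--277.

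\bibitem{HB} D. R. Heath--Brown, {\it The divisor function $d_3(n)$ in arithmetic progressions,} Acta Arith. 47 (1986), 29--56.

\bibitem{Hooley} C. Hooley, {\it On a new technique and its applications to the theory of numbers,} Proc. London Math. Soc. 38 (1979), 115--151.

\bibitem{Katz_GKM} N. M. Katz, {\it Gauss sums, Kloosterman sums, and monodromy groups,} Ann. of Math. Studies 116, Princeton University Press, 1988.

\bibitem{Katz_Betti} N. M. Katz, {\it Sums of Betti numbers in arbitrary characteristic,} Finite Fields Appl. 7 (2001), 29--44.

\bibitem{KL} N. M. Katz, G. Laumon, {\it Transformation de Fourier et majoration de sommes exponentielles,} Publ. Math. IH\'ES 62 (1985).

\bibitem{KMN} R. Khan, D. Mili\'cevi\'c, H. T. Ngo, {\it Nonvanishing of Dirichlet $L$--functions, II,} Math. Z. 300 (2022), 1603--1613.

\bibitem{KMS} E. Kowalski, Ph. Michel, W. Sawin, {\it Bilinear forms with Kloosterman sums and applications,} Ann. of Math. 186 (2017), 413--500.

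\bibitem{Laumon} G. Laumon, {\it Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil,} Publ. Math. IH\'ES 65 (1987), 131--210.

\bibitem{Linnik} Yu. V. Linnik, {\it All large numbers are sums of a prime and two squares (a problem of Hardy and Littlewood). II,} Mat. Sb. 53 (1961), 3--38.

\bibitem{MMS} N. Moshchevitin, B. Murphy, I. D. Shkredov, {\it Popular products and continued fractions,} Israel J. Math. 238 (2020), 807--835.

\bibitem{Pascadi} A. Pascadi, {\it Non--abelian amplification and bilinear forms with Kloosterman sums,} arXiv preprint, 2025.

\bibitem{Pisier} G. Pisier, {\it An inequality for $p$--orthogonal sums in non--commutative $L_p$,} Illinois J. Math. 44 (2000), 901--923.

\bibitem{SX} P. Sarnak, X. Xue, {\it Bounds for multiplicities of automorphic representations,} Duke Math. J. 64 (1991), 207--227.

\bibitem{Sharma} P. Sharma, {\it Bilinear sums with $GL(2)$ coefficients and the exponent of distribution of $d_3$,} Proc. London Math. Soc. 128 (2024).

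\bibitem{Shiu} P. Shiu, {\it A Brun--Titchmarsh theorem for multiplicative functions,} J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{Sh_Kl} I. D. Shkredov, {\it Modular hyperbolas and bilinear forms of Kloosterman sums,} J. Number Theory 220 (2021), 182--211.

\bibitem{Sh_girth} I. D. Shkredov, {\it On a girth--free variant of the Bourgain--Gamburd machine,} arXiv preprint, 2021.

\bibitem{WXZ} F. Wei, B. Xue, Y. Zhang, {\it General divisor functions in arithmetic progressions to large moduli,} Sci. China Math. 59 (2016), 1663--1668.

\end{thebibliography}

\end{document}
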